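\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathcal R}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bits}{\{0,1\}}

\title{On the classical cost of a verifiable quantum message}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a two-party search problem that can be solved with one message of $n$ qubits, and whose solutions can be checked with $v\le 2^n$ bits of communication. We study its randomised two-way communication complexity $\R(S)$.

We prove that
\[ \R(S)\in O\big(\sqrt{v\cdot 2^n}\big). \]
Anselm, Ding, Gilboa and Grewal asked whether an efficiently verifiable total search problem of this kind can require $\Omega(2^n)$ bits. The answer is therefore negative.

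We also show that the bound is tight up to a factor of $O(\sqrt n)$: for $n^5\le v\le 2^n/n^2$ we construct a total problem with verification cost $O(v)$ and $\R(S)\in\Omega(\sqrt{v\cdot2^n/n})$. So the largest efficiently verifiable advantage of $n$ qubits over classical interaction is $2^{n/2}$, up to factors polynomial in $n$. The best lower bound that we know from earlier work is $2^{n^{\Omega(1)}}$.
\end{abstract}

\section{Introduction}

Let $S\subseteq\mathcal X\times\mathcal Y\times\mathcal O$ be a search problem: Alice receives $x\in\mathcal X$, Bob receives $y\in\mathcal Y$, and Bob has to output a \emph{solution}, that is, some $s$ with $(x,y,s)\in S$. The problem is \emph{total} if every pair in $\mathcal X\times\mathcal Y$ has a solution. We write $\R(S)$ for the least cost of a public-coin two-way protocol that succeeds with probability at least $2/3$ on every input.

In an \emph{$n$-qubit protocol}, Alice sends a state of dimension $N=2^n$ and Bob measures it. There is no prior entanglement, and the success probability must again be at least $2/3$ on every input.

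We call $S$ \emph{$v$-verifiable} if there is a deterministic protocol of cost at most $v$ that tells Bob whether $(x,y,s)\in S$, when Alice holds $x$ and Bob holds $y$ and $s$. Anselm, Ding, Gilboa and Grewal~\cite{ADGG} call a problem \emph{efficiently verifiable} if solutions can be checked in time $\mathrm{poly}(n)$ with $\mathrm{poly}(n)$ queries to the inputs. Such a problem is $\mathrm{poly}(n)$-verifiable. They ask~\cite[Section 1.3]{ADGG} whether an efficiently verifiable total problem with an $n$-qubit protocol can have $\R(S)\in\Omega(2^n)$.

We show that it cannot. Every $v$-verifiable problem with an $n$-qubit protocol and $1\le v\le N$ satisfies
\[ \R(S)\in O\big(\sqrt{Nv}\big). \]
Conversely, for $n^5\le v\le N/n^2$ there is a total $O(v)$-verifiable problem with an $n$-qubit protocol and
\[ \R(S)\in\Omega\big(\sqrt{Nv/n}\big). \]
For $v=n^5$ this problem is efficiently verifiable in the sense of~\cite{ADGG}. The optimal exponent in their question is thus exactly $1/2$.

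\subsection*{Previous work}

Any $n$-qubit protocol can be simulated, up to a small constant error, with $O(2^n)$ bits. Montanaro~\cite{Mon} showed that this is optimal for sampling problems, and Anselm et al.~\cite{ADGG} showed it for total search problems. Their problem is not known to be efficiently verifiable. They also give an efficiently verifiable problem that needs $\Omega(2^n)$ bits \emph{one-way}, but it is easy for two-way protocols, as is Hidden Matching~\cite{BJK}.

For partial Boolean functions, $O(2^{n/2})$ bits suffice (see~\cite{Raz} and~\cite[Appendix A]{Mon}). Klartag and Regev~\cite{KR} proved a two-way lower bound of $\Omega(2^{n/3})$ for the Vector-in-Subspace problem, and Wang~\cite{Wang} has recently given tight bounds for it. These lower bounds do not concern verifiable problems: if a one-bit answer can be checked cheaply, then it can be found cheaply.

For verifiable total problems, G\"o\"os, Gur, Jain and Li~\cite{GGJL} proved a two-way lower bound of $2^{n^{\Omega(1)}}$. Their quantum protocol works even with simultaneous messages, which ours does not.

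\subsection*{Our approach}

For the upper bound we show that $T$ classical bits let Bob write down $O(N/T)$ candidates, one of which is likely to be a solution. He then checks them all.

The lower bound makes both halves of this strategy expensive. Alice's vector is slightly correlated with a few of Bob's measurement vectors, and Bob has to name one of those. Recognising them by their correlation is a Gap-Hamming problem, and recognising them by verification is a Disjointness problem. Since a given index is rarely the output, we need a Gap-Hamming bound for events of very small probability; it is proved in Section~\ref{s:gauss}.

This gives a promise problem. To make it total, we store a proof of the promise in the inputs and count a failed check of that proof as a solution. The idea comes from cheat sheets~\cite{ABK,ABB}, and it was used recently for total functions by Gavinsky~\cite{Gav} and Le Gall~\cite{LG}. In our setting a witness for the promise lists solutions, so the proof must not reveal its witness. We construct such proofs in Section~\ref{s:proofs}.

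\section{Replacing a quantum message by a list}\label{s:list}

The first step below is the usual random-hyperplane sketch for inner products~\cite{KNR}. Gosset and Smolin~\cite{GS} used related sketches to describe quantum states.

\begin{lemma}\label{l:list}
Let $1\le T\le N$. Every $n$-qubit protocol can be turned into a public-coin protocol in which Alice sends $T$ bits and Bob outputs a list of $\lceil168N/T\rceil$ answers, with the following property. On every input, if the quantum output belongs to a set $G$ with probability $P$, then the list meets $G$ with probability at least $P/4$.
\end{lemma}

\begin{proof}
The conclusion is linear in $P$. Alice can privately sample a pure state from her mixed state, so we may assume that she sends a unit vector $\psi\in\mathbb C^N$. Refine Bob's measurement into rank-one operators $\lambda_k|u_k\rangle\langle u_k|$, where $\|u_k\|=1$ and each $k$ is labelled by an answer. These operators sum to the identity, so $\sum_k\lambda_k=N$. Outcome $k$ has probability $p_k=\lambda_k|\ip{u_k|\psi}|^2$. We regard $G$ as a set of outcomes.

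Identify $\mathbb C^N$ with $\RR^{2N}$, and let $g_1,\dots,g_T$ be public independent standard Gaussian vectors. Alice sends the signs of the real inner products $\ip{g_t,\psi}$, and Bob forms
\[ \varphi=\frac{\sqrt{\pi/2}}{T}\sum_{t=1}^T\operatorname{sign}\ip{g_t,\psi}\cdot g_t . \]
Then $\E\varphi=\psi$, and the variance of $\varphi$ in any real unit direction is at most $\pi/(2T)$. Hence
\[ \E\,|\ip{u_k|\varphi-\psi}|^2\le\pi/T
\qquad\text{and}\qquad
\E\,\|\varphi\|^2\le1+\pi N/T . \]
Bob draws the entries of his list independently, choosing $k$ with probability proportional to
\[ W_k=\lambda_k\big(|\ip{u_k|\varphi}|^2+8\pi/T\big). \]

Call $k$ \emph{good} if $|\ip{u_k|\varphi-\psi}|^2\le8\pi/T$. A good $k$ has $W_k\ge p_k/2$, and each $k$ is good with probability at least $7/8$. By Markov's inequality, with probability at least $3/4$ the good outcomes in $G$ have total $p$-weight at least $P/2$. Also with probability at least $3/4$,
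\[ \sum_kW_k=\|\varphi\|^2+8\pi N/T\le4+12\pi N/T\le42N/T . \]
Both events occur with probability at least $1/2$. When they do, each draw lands in $G$ with probability at least $PT/(168N)$, so the list meets $G$ with probability at least $1-e^{-P}\ge P/2$.
\end{proof}

Take $T=\lceil\sqrt{Nv}\rceil$, and let $G$ be the set of solutions. The players run the protocol of Lemma~\ref{l:list} seven times and verify every candidate. They find a solution with probability at least $1-(5/6)^7>0.72$. We have proved:

\begin{theorem}\label{t:upper}
Let $1\le v\le N$. If $S$ is $v$-verifiable and has an $n$-qubit protocol, then $\R(S)\in O(\sqrt{Nv})$.
\end{theorem}

The argument treats each input separately, so it also covers promise problems. A bounded-error verifier can be used too, after $O(n)$ repetitions.

\section{Rare events under correlated inputs}\label{s:gauss}

Let $\gamma$ be the standard Gaussian measure on $\RR^N$. For $|\rho|<1$, let $\gamma_\rho$ be the law of a pair $(X,Y)$ of standard Gaussian vectors whose coordinate pairs $(X_j,Y_j)$ are independent and have correlation $\rho$. In this section, entropy $H$, mutual information $I$ and relative entropy $D$ are measured in nats.

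A protocol needs $\Omega(1/\rho^2)$ bits to tell $\gamma_\rho$ from $\gamma_0$~\cite{CR,HLPS}. We need a multiplicative form of this statement. Our tool is the following inequality.

\begin{fact}[Talagrand~\cite{Tal}]\label{f:tal}
Every probability measure $\nu$ on $\RR^N$ has a coupling $X\sim\nu$, $G\sim\gamma$ with $\E\|X-G\|^2\le2D(\nu\|\gamma)$.
\end{fact}

The next lemma is a relative of the rectangle bound of Chakrabarti and Regev~\cite{CR}. It is also close to the improved transport and reverse hypercontractive inequalities for centred or symmetric measures~\cite{Fat,NT}.

\begin{lemma}\label{l:rect}
Let $A,B\subseteq\RR^N$ have positive measure, and let $m_A,m_B$ be the means of $\gamma$ conditioned on them. Put $\Delta=-\ln(\gamma(A)\gamma(B))$. Then for $0<\rho<1$,
\[ \gamma_\rho(A\times B)\ge\gamma(A)\gamma(B)\cdot
\exp\Big(\frac{\rho\ip{m_A,m_B}-2\rho^2\Delta}{1-\rho^2}\Big). \]
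\end{lemma}

\begin{proof}
Draw $(G,G')\sim\gamma_\rho$. Using Fact~\ref{f:tal}, draw $X=G+U\sim\gamma(\cdot|A)$ given $G$, and independently draw $Y=G'+V\sim\gamma(\cdot|B)$ given $G'$. Then
\[ \E U=m_A,\qquad \E V=m_B,\qquad \E\|U\|^2+\E\|V\|^2\le2\Delta . \]
Let
\[ \iota(x,y)=\ln\frac{d\gamma_\rho}{d\gamma_0}(x,y)
=\mathrm{const}+\frac{2\rho\ip{x,y}-\rho^2\|x\|^2-\rho^2\|y\|^2}{2(1-\rho^2)} . \]
The law $\nu$ of $(X,Y)$ is supported on $A\times B$. By data processing, $I(X;Y)\le I(G;G')=\E\,\iota(G,G')$. Therefore
\begin{equation}\label{e:kl}
\begin{aligned}
-\ln\gamma_\rho(A\times B)\le D(\nu\|\gamma_\rho)
&=I(X;Y)+\Delta-\E\,\iota(X,Y)\\
&\le\Delta-\E[\iota(X,Y)-\iota(G,G')] .
\end{aligned}
\end{equation}
We have $\E\ip{U,G'}=\rho\,\E\ip{U,G}$ and $\E\ip{G,V}=\rho\,\E\ip{G',V}$. So the terms that are linear in $U$ or in $V$ cancel, and
\[ \E[\iota(X,Y)-\iota(G,G')]
=\frac{2\rho\,\E\ip{U,V}-\rho^2\big(\E\|U\|^2+\E\|V\|^2\big)}{2(1-\rho^2)} . \]
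Finally, $\E\ip{U,V}=\E\ip{\E[U|G],\E[V|G']}$. The maximal correlation of $G$ and $G'$ is $\rho$, so
\[ \E\ip{U,V}\ge\ip{m_A,m_B}-\rho\sqrt{\E\|U\|^2\cdot\E\|V\|^2}
\ge\ip{m_A,m_B}-\rho\Delta . \]
Substituting into~\eqref{e:kl} gives the lemma.
\end{proof}

\begin{lemma}\label{l:rare}
Let $\RR^N\times\RR^N$ be partitioned into at most $2^T$ measurable rectangles, and let $\mathcal E$ be a union of some of them. If $1\le\Lambda<T$ and $0\le\rho\le1/2$, then
\[ \gamma_\rho(\mathcal E)+e^{-\Lambda}\le
e^{10\rho\sqrt{\Lambda T}}\big(\gamma_0(\mathcal E)+e^{-\Lambda}\big). \]
\end{lemma}

\begin{proof}
Let $p=\gamma_0(\mathcal E)$. We first show that
\begin{equation}\label{e:lev}
\E_{\gamma_0}\big[\ip{X,Y}1_{\mathcal E}\big]\le5\sqrt{\Lambda T}\,(p+e^{-\Lambda}).
\end{equation}
(This is a small-probability form of the level-one bound of Girish, Sinha, Tal and Wu~\cite{GSTW}.) We may assume that $p>0$. Let $A\times B$ be the rectangle containing $(X,Y)\sim\gamma_0$. Put $Z=\ip{m_A,m_B}$, and let $\Delta$ be as in Lemma~\ref{l:rect}. The left side of~\eqref{e:lev} equals $p\cdot\E[Z|\mathcal E]$. Moreover,
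\[ \E[\Delta|\mathcal E]=H(A\times B\,|\,\mathcal E)+\ln(1/p)\le T+\ln(1/p). \]
Apply Lemma~\ref{l:rect} with correlation $t=\sqrt{\Lambda/T}$, and sum over the rectangles in $\mathcal E$:
\[ p\cdot\E\Big[\exp\Big(\frac{tZ-2t^2\Delta}{1-t^2}\Big)\,\Big|\,\mathcal E\Big]
\le\gamma_t(\mathcal E)\le1 . \]
By Jensen's inequality,
\[ \E[Z|\mathcal E]\le\frac{\ln(1/p)}t+2t\big(T+\ln(1/p)\big)\le\frac{3\ln(1/p)}t+2tT . \]
Since $p\ln(1/p)\le p\Lambda+e^{-\Lambda}$, inequality~\eqref{e:lev} follows.

Now put $p(\rho)=\gamma_\rho(\mathcal E)$, and write
\[ X=\sqrt\rho\,W+\sqrt{1-\rho}\,X',\qquad Y=\sqrt\rho\,W+\sqrt{1-\rho}\,Y', \]
where $W\sim\gamma$ is independent of $(X',Y')$. If $(X',Y')\sim\gamma_s$, then $(X,Y)\sim\gamma_{\rho+(1-\rho)s}$. The derivative of $d\gamma_s/d\gamma_0$ at $s=0$ is $\ip{x,y}$, so
\[ (1-\rho)\,p'(\rho)=\E\big[\ip{X',Y'}1_{\mathcal E}(X,Y)\big], \]
with $W,X',Y'$ independent. For fixed $W$, our partition is a partition of the pairs $(X',Y')$ into at most $2^T$ rectangles. Apply~\eqref{e:lev} to it and average over $W$. For $\rho\le1/2$ this gives $p'(\rho)\le10\sqrt{\Lambda T}\,(p(\rho)+e^{-\Lambda})$, which integrates to the statement.
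\end{proof}

\section{Proofs that do not reveal their witness}\label{s:proofs}

Suppose that $x$ and $y$ each determine a Boolean circuit of size $N^{O(1)}$, and that both circuits read the same string $w$. Call $w$ a \emph{witness} for $(x,y)$ if both circuits accept it.

\begin{lemma}\label{l:proof}
There are a prime $q\in O(n^2)$, a length $L\in q^{O(n)}$, a prover that maps $x,y,w$ and random coins $\omega$ to a string $\pi\in\F_q^L$, and a randomised test, with the following properties.
\begin{enumerate}
\item \emph{Locality.} The test uses a random string $r$ of $O(n^3\log n)$ bits, which determines $O(n^3)$ positions of $\pi$. It accepts if the symbols in these positions satisfy two conditions, one determined by $(x,r)$ and one by $(y,r)$.
\item \emph{Completeness.} If $w$ is a witness, then the test accepts the prover's string for all $\omega$ and $r$.
\item \emph{Soundness.} If there is no witness, then every $\pi$ is rejected with probability at least $3/4$.
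\item \emph{Indistinguishability.} For fixed $(x,y)$, the joint distribution of any $N$ symbols of the prover's string is the same for all witnesses $w$.
\item \emph{Separability.} Each position belongs to Alice or to Bob. The prover's symbol there is a function of $(x,w,\omega)$ in the first case, and of $(y,w,\omega)$ in the second. This holds whether or not $w$ is a witness.
\end{enumerate}
\end{lemma}

The construction is a sumcheck proof~\cite{LFKN,BFL}. It uses the commitments by subcube sums of Chiesa, Forbes, Gur and Spooner~\cite{CFGS}, and a variant of the antisymmetric masks of Gur, O'Connor and Spooner~\cite{GOS}. We give it in full, since we need the last property. We use the following low-degree test.

\begin{fact}[Rubinfeld and Sudan~\cite{RS}]\label{f:rs}
Let $q>d+1$ be prime and $f:\F_q^k\to\F_q$. For uniform $z,z'\in\F_q^k$, test whether $\sum_{j=0}^{d+1}(-1)^j\binom{d+1}jf(z+jz')=0$. Polynomials of total degree at most $d$ always pass. If $f$ fails with probability at most $1/(2(d+2)^2)$, then $f$ agrees with such a polynomial outside a $1/(d+2)^2$ fraction of the points.
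\end{fact}

Write $\F=\F_q$. Let $V_k$ be the space of polynomials in $k$ variables with degree at most $2$ in each. Let $\sigma(f)$ be the sum of $f$ over the Boolean cube. The next observation is from~\cite{AW}.

\begin{claim}\label{c:e}
For every $\Gamma\subseteq\F^k$ with $|\Gamma|<2^k$, some $e\in V_k$ vanishes on $\Gamma$ and has $\sigma(e)=1$.
\end{claim}

\begin{proof}
By counting dimensions, a non-zero multilinear polynomial $g$ vanishes on $\Gamma$. It is non-zero at some Boolean point $b$. Multiply $g/g(b)$ by the multilinear indicator of $b$.
\end{proof}

\subsection{The prover and the test}

Choose $k\in O(n)$ large enough, with $2^k>2N$. Put $K=4k+2$ and $d=4K$, and take a prime $q$ between $100K(d+1)$ and $200K(d+1)$.

\paragraph{Equations.}
Let $s\in\F^{2^k}$ consist of $s_0=1$, the bits of $w$, and padding. Let $s^A\in\F^{2^k}$ list the values of the gates of Alice's circuit on $w$, with padding. We assume that these are NAND gates. Her circuit is described by the equation $s_0^2=1$, together with
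\begin{itemize}
\item $t^2=s_0t$ for each input bit $t$;
\item $s_0t=s_0^2-t_1t_2$ for each gate $t$ with inputs $t_1,t_2$;
\item $s_0t=s_0^2$ for the output gate $t$.
\end{itemize}
Each equation sets a homogeneous quadratic form equal to a constant. Pad the system to $2^k$ equations, and index the vector $\bar s=(s,s^A)$ by $\bits^{k+1}$. The system then reads
\[ \sum_{z,z'\in\bits^{k+1}}A(\xi,z,z')\,\bar s_z\bar s_{z'}=c(\xi)
\qquad\text{for all }\xi\in\bits^k . \]
Extend $A$ and $c$ to multilinear polynomials; they depend only on $x$. Bob has an analogous system in $(s,s^B)$.

Any common solution of the two systems has $s_0=\pm1$, and negating all the variables preserves the equations. So a common solution exists exactly when a witness exists.

\paragraph{Commitments.}
A \emph{commitment} to $s$ is a uniformly random polynomial $C(\zeta,\eta)$, with $\zeta,\eta\in\F^k$, subject to the following conditions. It is multilinear in $\zeta$, it has degree at most $2$ in each variable of $\eta$, and
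\[ \sum_{\eta\in\bits^k}C(\zeta,\eta)=s_\zeta\qquad\text{for all }\zeta\in\bits^k . \]
The proof contains the tables of independent commitments $C_0,C_A,C_B$ to $s,s^A,s^B$.

\paragraph{Sums.}
We describe Alice's side; Bob's side is the same, with fresh randomness. For $z=(z_0,\zeta)$, put
\[ \bar C(z,\eta)=(1-z_0)\,C_0(\zeta,\eta)+z_0\,C_A(\zeta,\eta). \]
For each $\xi\in\F^k$, define $F_\xi\in V_K$ by
\[ F_\xi(z,\eta,z',\eta')=A(\xi,z,z')\,\bar C(z,\eta)\,\bar C(z',\eta') . \]
If her system is satisfied, then $\sigma(F_\xi)=c(\xi)$. Choose an independent uniform $Q_\xi\in V_{2K}$, and for $\theta,\theta'\in\F^K$ put
\begin{equation}\label{e:H}
H_\xi(\theta,\theta')=F_\xi(\theta)\prod_{j=1}^K(1-\theta'_j)+Q_\xi(\theta,\theta')-Q_\xi(\theta',\theta).
\end{equation}
Note that $\sigma(H_\xi)=\sigma(F_\xi)$, whatever $Q_\xi$ is. For every $\xi$ the proof contains the table of $Q_\xi$. For every prefix $t\in\F^j$ with $0\le j<2K$, it also contains the three coefficients of
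\[ g_t(u)=\sum_{b\in\bits^{2K-j-1}}H_\xi(t,u,b). \]

\paragraph{The test.}
Choose $\xi\in\F^k$ uniformly. Apply the test of Fact~\ref{f:rs}, repeated $5(d+2)^2$ times, to the three commitment tables and to the table $Q_\xi$ of each side. Then choose $t\in\F^{2K}$ uniformly, and on each side check that
\begin{gather*}
g_\emptyset(0)+g_\emptyset(1)=c(\xi),\\
g_{t_1\dots t_j}(0)+g_{t_1\dots t_j}(1)=g_{t_1\dots t_{j-1}}(t_j)\qquad(1\le j<2K),\\
g_{t_1\dots t_{2K-1}}(t_{2K})=H_\xi(t).
\end{gather*}
The value $H_\xi(t)$ is computed by~\eqref{e:H} from six table entries. Each of them is at a uniformly distributed position of its table.

\subsection{Proof of Lemma~\ref{l:proof}}

Locality, completeness and separability follow directly from the construction. For separability, note that a commitment can be sampled by adding a fixed commitment to a random commitment to $0$.

\paragraph{Soundness.}
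Suppose that there is no witness. Call a table \emph{far} if it differs from every polynomial of total degree at most $d$ on more than a $1/(d+2)^2$ fraction of the points. A far table that is tested is rejected with probability at least $0.9$.

So assume that no commitment table is far, and replace each by a nearest polynomial. Summing these over Boolean $\eta$ defines vectors $s,s^A,s^B$. They violate one of the two systems, say Alice's. Define $F_\xi$ from the three polynomials. Then $\sigma(F_\xi)-c(\xi)$ is a non-zero multilinear polynomial in $\xi$, so it vanishes with probability at most $k/q$.

Fix a $\xi$ at which it does not vanish. If her table $Q_\xi$ is far, the test rejects with probability at least $0.9$. Otherwise, replace this table too by a nearest polynomial. Now~\eqref{e:H} defines a polynomial of degree at most $d+1$ in each variable, whose sum is not $c(\xi)$. As usual in sumcheck, a wrong $g_{t_1\dots t_{j-1}}$ agrees with the true partial sum at $t_j$ with probability at most $(d+1)/q$. The six table entries equal the values of the polynomials except with probability $6/(d+2)^2$. So for this $\xi$ the test accepts with probability at most
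\[ 2K(d+1)/q+6/(d+2)^2<0.1 . \]
Altogether, it rejects with probability at least $0.9\,(1-k/q)>3/4$.

\paragraph{Indistinguishability.}
Fix $N$ positions and two witnesses. For each side and each $\xi$, let $\Gamma_\xi$ be the set of all $\theta\in\F^K$ such that some chosen position is an entry $Q_\xi(\theta,\cdot)$, or a coefficient of a $g_t$ whose prefix $t$ begins with $\theta$. The symbols in the chosen positions are determined by:
\begin{itemize}
\item the values of each commitment on a fixed set of at most $2N$ points, which we take to include the points needed to evaluate every $F_\xi$ on $\Gamma_\xi$;
\item the polynomials $Q_\xi(\theta,\cdot)$ and $Q_\xi(\cdot,\theta)$, for $\theta\in\Gamma_\xi$;
\item the polynomials
\[ P_\xi(\theta)=F_\xi(\theta)+\sum_{\theta'\in\bits^K}\big(Q_\xi(\theta,\theta')-Q_\xi(\theta',\theta)\big), \]
which determine every $g_t$ with a prefix shorter than $K$.
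\end{itemize}
We couple the two proofs so that all these data agree.

Let $C$ be a commitment to $s$, and let $s'$ be the corresponding vector for the second witness. By Claim~\ref{c:e}, choose $e\in V_k$ with $\sigma(e)=1$ that vanishes on the $\eta$-parts of the $2N$ points. Write $\hat s,\hat s'$ for the multilinear extensions. Then $C+(\hat s'-\hat s)(\zeta)\,e(\eta)$ is distributed as a commitment to $s'$, and it agrees with $C$ on those points. Couple all three commitments in this way.

The resulting polynomials $F_\xi$ and $F'_\xi$ agree on $\Gamma_\xi$, and both have sum $c(\xi)$. Choose $e\in V_K$ with $\sigma(e)=1$ that vanishes on $\Gamma_\xi$, and put
\[ Q'_\xi(\theta,\theta')=Q_\xi(\theta,\theta')+(F_\xi-F'_\xi)(\theta)\cdot e(\theta') . \]
Given the commitments, the polynomials $Q'_\xi$ are again uniform and independent. The added term vanishes if $\theta$ or $\theta'$ lies in $\Gamma_\xi$. Since $\sigma(e)=1$ and $\sigma(F_\xi-F'_\xi)=0$, it increases the sum in the definition of $P_\xi$ by exactly $F_\xi-F'_\xi$. Hence $P'_\xi=P_\xi$, as required. \qed

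\section{Tightness: a total problem that needs $\Omega(\sqrt{Nv/n})$ bits}\label{s:tight}

Let $n$ be large, $n^5\le v\le N/n^2$ and $M=\lfloor N/400\rfloor$.

\subsection{The problem}

Alice's \emph{basic input} is $x=(\psi,a)$, and Bob's is $y=(U,b)$. Here:
\begin{itemize}
\item $\psi\in\RR^N$ has norm at most $1$;
\item $U\in\RR^{M\times N}$ has rows $u_1,\dots,u_M$ and operator norm at most $1$;
\item the entries of $\psi$ and $U$ are integer multiples of $N^{-2}$;
\item $a,b\in\bits^{M\times v}$.
\end{itemize}
An index $i\in[M]$ is \emph{marked} if $a_{ik}=b_{ik}=1$ for some $k\in[v]$.

Let $w=(I,\kappa,h)$, where $\emptyset\ne I\subseteq[M]$, $\kappa:I\to[v]$, and $h\in[-M,M]^N$ has entries that are integer multiples of $N^{-2}$. The two circuits accept $w$ under the following conditions:
\begin{align*}
\text{Alice:}\quad&a_{j,\kappa(j)}=1\text{ for all }j\in I,\quad\text{and}\quad\ip{h,\psi}^2\ge\tfrac34|I|;\\
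\text{Bob:}\quad&b_{j,\kappa(j)}=1\text{ for all }j\in I,\quad\text{and}\quad h=\textstyle\sum_{j\in I}u_j .
\end{align*}
Apply Lemma~\ref{l:proof} to these circuits, and choose $\ell\in O(n)$ with $q^{\ell/2}\ge2qL$.

Besides the basic inputs, Alice and Bob receive arbitrary \emph{shares} $\alpha,\beta\in(\F^{\ell+1})^L$. These encode the string $\pi(\alpha,\beta)\in\F^L$ given by
\[ \pi_j=\alpha_{j,0}+\beta_{j,0}+\sum_{t=1}^\ell\alpha_{j,t}\beta_{j,t}. \]
The problem $S_{n,v}$ is to output a pair $(i,r)$ such that $i$ is marked, or the test with random string $r$ rejects $\pi(\alpha,\beta)$.

\begin{claim}\label{c:q}
The problem $S_{n,v}$ is total and $O(v)$-verifiable. It has an $n$-qubit protocol that succeeds with probability at least $3/4$ on every input.
\end{claim}

\begin{proof}
To verify $(i,r)$, Bob sends this pair to Alice. The players exchange row $i$ of $a$ and $b$ and their shares of the $O(n^3)$ tested symbols. Each of them then checks one condition of the test. The cost is $O(v+n^4\log n)$, which is $O(v)$.

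In the quantum protocol Alice sends $\psi/\|\psi\|$, or any state if $\psi=0$. Bob measures with the operators $u_iu_i^\top$, $i\in[M]$, and $\mathrm{Id}-U^\top U$. He outputs the observed index $i$ (any index in the last case) and a random $r$.

If there is no witness, the test rejects with probability at least $3/4$. If $(I,\kappa,h)$ is a witness, then all indices in $I$ are marked, and Bob observes one of them with probability at least
\[ \sum_{j\in I}\ip{u_j,\psi}^2\ge\ip{h,\psi}^2/|I|\ge3/4 . \]
In particular, a solution always exists.
\end{proof}

The test uses $x$ only through one value of $A$ and one value of $c$, and it uses $y$ similarly. Let us include the tables of these polynomials in the encoding of each player's input. This does not affect communication. A solution can then be checked with $\mathrm{poly}(n,v)$ time and queries, so $S_{n,n^5}$ is efficiently verifiable in the sense of~\cite{ADGG}.

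\subsection{The hard distribution}

Put
\[ m=\big\lceil\sqrt{Nvn}\,\big\rceil,\qquad
\rho=\sqrt{0.9/m},\qquad
T=\big\lfloor10^{-5}\sqrt{Nv/n}\big\rfloor . \]
Then $m\in o(N)$ and $n<T<N/2$. Let $J,J',I\subseteq[M]$ have size $m-1$ or $m$, with $I\subseteq J\cap J'$. We define an input distribution $\mu(J,J',I)$, in which $J$ governs the vectors, $J'$ the marks, and $I$ the proof.

\paragraph{Vectors.}
Let $G,Y_1,\dots,Y_M\sim\gamma$ be independent, and put
\[ X=\sqrt{1-\rho^2|J|}\;G+\rho\sum_{j\in J}Y_j . \]
Obtain $\psi$ from $X/(1.01\sqrt N)$, and $\tilde u_j$ from $Y_j/(1.06\sqrt N)$, by rounding each entry to the nearest multiple of $N^{-2}$ in $[-1,1]$. Let $U$ have rows $\tilde u_j$. If $\psi$ or $U$ has norm greater than $1$, replace it by $0$.

\paragraph{Marks.}
For each $j\in J'$, choose $\kappa(j)\in[v]$ uniformly and set $a_{j,\kappa(j)}=b_{j,\kappa(j)}=1$. At every other position $(j,k)$, a fair coin $\delta_{jk}$ selects one of the bits $a_{jk},b_{jk}$. That bit is uniform, and the other one is $0$. The marked indices are exactly those in $J'$.

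\paragraph{Shares.}
Run the prover on $w_I=(I,\kappa|_I,\sum_{j\in I}\tilde u_j)$ to obtain $\pi$. Choose $(\alpha,\beta)$ uniformly subject to $\pi(\alpha,\beta)=\pi$.

The shares can be sampled as follows. At a position $j$ that belongs to Alice, choose all coordinates of $\alpha_j,\beta_j$ except $\alpha_{j,0}$ uniformly, and solve for $\alpha_{j,0}$. At a position that belongs to Bob, solve for $\beta_{j,0}$ instead. Let $\Omega$ consist of these uniform choices and the prover's coins. Separability gives
\begin{equation}\label{e:sep}
\alpha\text{ is a function of }(x,w_I,\Omega),\qquad
\beta\text{ is a function of }(y,w_I,\Omega).
\end{equation}

The hard distribution is $\mu(J,J,J)$, where $J$ is a uniformly random $m$-subset of $[M]$.

\begin{claim}\label{c:wit}
Under $\mu(J,J',I)$, the string $w_I$ is a witness with probability $1-e^{-\Omega(N)}$.
\end{claim}

\begin{proof}
The vectors $X$ and $|I|^{-1/2}\sum_{j\in I}Y_j$ are standard Gaussians with correlation $\rho\sqrt{|I|}>0.945$. The matrix with rows $Y_j$ has norm greater than $\sqrt N+\sqrt M+t$ with probability at most $e^{-t^2/2}$~\cite{DS}. Using also the tail bounds for $\chi^2$ variables, we see that with probability $1-e^{-\Omega(N)}$ this norm is at most $1.055\sqrt N$, and
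\[ \|X\|\le1.005\sqrt N,\qquad\Big\langle\sum_{j\in I}Y_j,X\Big\rangle\ge0.94N\sqrt{|I|}. \]
In that case rounding changes $\psi$, $U$ and $h$ by $o(1)$ in norm, and nothing is replaced by $0$. Hence $\ip{h,\psi}\ge0.87\sqrt{|I|}$, and $0.87^2>3/4$.
\end{proof}

\subsection{Removing one planted index}

Fix a deterministic protocol of cost at most $T-n$, and let Bob append his index $i$ to the transcript $\Pi$. The transcript now has at most $T$ bits. Let $\mathcal E_i$ be the event that the index is $i$.

Fix $J_0\subseteq[M]$ of size $m-1$. For $i\notin J_0$, write $J_i=J_0\cup\{i\}$. We remove $i$ first from the proof, then from the vectors, and finally from the marks. The first step is the standard Fourier argument for composition with a gadget of small discrepancy (compare~\cite{She}).

\begin{claim}\label{c:1}
$\mu(J_i,J_i,J_i)(\mathcal E_i)\le\mu(J_i,J_i,J_0)(\mathcal E_i)+1/N$.
\end{claim}

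\begin{proof}
Condition on the vectors and the marks, which have the same distribution in both experiments. By Claim~\ref{c:wit}, both $w_{J_i}$ and $w_{J_0}$ are witnesses, except with probability $e^{-\Omega(N)}$. Assume that they are.

Let $\epsilon=e^{2\pi\sqrt{-1}/q}$. For $\chi\in\F^L$, let $|\chi|$ be the number of its non-zero entries. In either experiment, the density of $(\alpha,\beta)$ with respect to the uniform distribution is
\[ \sum_{\chi\in\F^L}\E\big[\epsilon^{-\ip{\chi,\pi}}\big]\cdot\epsilon^{\ip{\chi,\pi(\alpha,\beta)}}, \]
where the expectation is over the prover's string. By indistinguishability, the coefficients with $|\chi|\le N$ are the same in the two experiments.

For $t\ne0$, the $q^\ell\times q^\ell$ matrix $(\epsilon^{t\ip{z,z'}})_{z,z'}$ is $q^{\ell/2}$ times a unitary matrix. So for every rectangle $R$ and uniform $(\alpha,\beta)$,
\[ \big|\E\big[1_R\cdot\epsilon^{\ip{\chi,\pi(\alpha,\beta)}}\big]\big|\le q^{-\ell|\chi|/2}. \]
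The two probabilities of $R$ therefore differ by at most
\[ 2\sum_{j>N}(qL)^jq^{-\ell j/2}\le2^{1-N}. \]
The event $\mathcal E_i$ is a disjoint union of at most $2^T\le2^{N/2}$ rectangles, and the claim follows.
\end{proof}

\begin{claim}\label{c:2}
$\mu(J_i,J_i,J_0)(\mathcal E_i)\le2\,\mu(J_0,J_i,J_0)(\mathcal E_i)+2/N$.
\end{claim}

\begin{proof}
Condition on $a,b,\kappa,\Omega$ and on all $Y_j$ with $j\ne i$. This fixes $w_{J_0}$. Put
\[ X^\circ=\frac{X-\rho\sum_{j\in J_0}Y_j}{\sqrt{1-\rho^2(m-1)}},\qquad
\rho'=\frac{\rho}{\sqrt{1-\rho^2(m-1)}}\le\frac3{\sqrt m}. \]
By~\eqref{e:sep}, Alice's whole input is now a function of $X^\circ$, and Bob's is a function of $Y_i$. These functions are the same in both experiments. The pair $(X^\circ,Y_i)$ has law $\gamma_{\rho'}$ in the first experiment and $\gamma_0$ in the second.

Apply Lemma~\ref{l:rare} with $\Lambda=n$. We have $e^{-n}\le1/N$ and
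\[ 10\rho'\sqrt{nT}\le30\sqrt{nT/m}\le30\sqrt{10^{-5}}<\ln2 . \]
Averaging over the conditioning gives the claim.
\end{proof}

For the last step we use the information argument of Bar-Yossef, Jayram, Kumar and Sivakumar. Let $h^2(P,Q)=\frac12\|\sqrt P-\sqrt Q\|_2^2$ be the squared Hellinger distance. From now on, information is measured in bits.

\begin{fact}[\cite{BJKS}]\label{f:bjks}
Consider a private-coin protocol on two input bits $a,b$, with transcript distributions $\Pi_{ab}$. Let a fair coin $\delta$ select one of the bits to be uniform, the other one being $0$. Then
\[ I(a,b;\Pi\,|\,\delta)\ge\tfrac14h^2(\Pi_{01},\Pi_{10})=\tfrac14h^2(\Pi_{00},\Pi_{11}). \]
\end{fact}

\begin{claim}\label{c:3}
$\sum_{i\notin J_0}\mu(J_0,J_i,J_0)(\mathcal E_i)\le4+16T/v$.
\end{claim}

\begin{proof}
Let $\mu_0=\mu(J_0,J_0,J_0)$. Let $W$ consist of $X$, all the $Y_j$, $\Omega$, $\kappa|_{J_0}$, and the rows of $a$ and $b$ indexed by $J_0$. By~\eqref{e:sep}, Alice's input is a function of $(W,a)$ and Bob's is a function of $(W,b)$. Let $\delta$ be the collection of the coins $\delta_{ik}$ with $i\notin J_0$, and put
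\[ I_{ik}=I(a_{ik},b_{ik};\Pi\,|\,\delta,W)\qquad\text{under }\mu_0 . \]
The pairs $(a_{ik},b_{ik})$ with $i\notin J_0$ are independent given $(\delta,W)$. Hence
\[ \sum_{i\notin J_0}\sum_{k=1}^vI_{ik}\le H(\Pi)\le T . \]

Fix $(i,k)$, and condition on $W$ and on all coins in $\delta$ except $\delta_{ik}$. Each other pair of bits can now be sampled privately by one player. We obtain a private-coin protocol on $(a_{ik},b_{ik})$. For this protocol,
\[ \sqrt{\Pi_{11}(\mathcal E_i)}\le\sqrt{\Pi_{00}(\mathcal E_i)}+\sqrt2\,h(\Pi_{00},\Pi_{11}), \]
and so $\Pi_{11}(\mathcal E_i)\le2\Pi_{00}(\mathcal E_i)+4h^2(\Pi_{00},\Pi_{11})$. Under $\mu_0$, the pair $(a_{ik},b_{ik})$ equals $(0,0)$ with probability $1/2$. Apply Fact~\ref{f:bjks} and average over the conditioning:
\[ \mu(J_0,J_i,J_0)(\mathcal E_i\,|\,\kappa(i)=k)\le4\mu_0(\mathcal E_i)+16I_{ik}. \]
Now average over $k$ and sum over $i$. The claim follows because the events $\mathcal E_i$ are disjoint.
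\end{proof}

\subsection{Putting the bounds together}

By Claims~\ref{c:1}, \ref{c:2} and~\ref{c:3}, every $J_0$ of size $m-1$ satisfies
\[ \sum_{i\notin J_0}\mu(J_i,J_i,J_i)(\mathcal E_i)\le\frac{3M}N+8+\frac{32T}v\le9+\frac{32T}v . \]
The pairs $(J,i)$ with $|J|=m$ and $i\in J$ correspond bijectively to the pairs $(J_0,i)$ with $|J_0|=m-1$ and $i\notin J_0$. So under the hard distribution, the protocol outputs a marked index with probability at most
\[ \frac{\binom M{m-1}}{\binom Mm}\Big(9+\frac{32T}v\Big)
=\frac m{M-m+1}\Big(9+\frac{32T}v\Big)
\le\frac{500m}N\Big(9+\frac{32T}v\Big)\le0.16+o(1). \]
By Claim~\ref{c:wit} and completeness, except with probability $e^{-\Omega(N)}$ no string $r$ makes the test reject. In that case every solution has a marked index. Thus every deterministic protocol of cost at most $T-n$ succeeds with probability less than $1/2$. Fixing the coins of a randomised protocol, we get $\R(S_{n,v})>T-n$.

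Together with Claim~\ref{c:q}, this gives:

\begin{theorem}\label{t:lower}
Let $n$ be sufficiently large and $n^5\le v\le N/n^2$. The problem $S_{n,v}$ is total and $O(v)$-verifiable, it has an $n$-qubit protocol with success probability at least $3/4$ on every input, and
\[ \R(S_{n,v})\in\Omega\big(\sqrt{Nv/n}\big). \]
In particular, an efficiently verifiable total search problem with an $n$-qubit protocol can require $\Omega(2^{n/2})$ bits of randomised two-way communication.
\end{theorem}

\section{Conclusions}

Theorems~\ref{t:upper} and~\ref{t:lower} show that $n$ qubits can do the work of $\sqrt{v\cdot2^n}$ classical bits on a problem with verification cost $v$, and of no more, up to a factor of $O(\sqrt n)$. This holds throughout the range $n^5\le v\le2^n/n^2$.

Three questions remain:
\begin{itemize}
\item Can the factor $\sqrt n$ be removed?
\item Our hard problem has inputs of length $2^{O(n\log n)}$, and Bob's measurement is unstructured. Is the exponent $1/2$ attained with inputs of length $2^{O(n)}$ and a simple measurement?
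\item What is the optimal exponent for verifiable problems when the quantum messages are simultaneous, as in~\cite{GGJL}?
\end{itemize}

\end{document}
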